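\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage{enumitem,float}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\floatstyle{boxed}
\newfloat{algobox}{t}{loa}
\floatname{algobox}{Algorithm}

\newcommand{\tow}{\operatorname{tow}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\E}{\mathbb E}
\newcommand{\calL}{\mathcal L}
\newcommand{\calC}{\mathcal C}
\newcommand{\calW}{\mathcal W}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\na}{\mathsf a}
\newcommand{\nb}{\mathsf b}

\title{Maximum-Weight Matching in Random-Order Streams:\\
Linear Space and a Tower-Type Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
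\begin{document}
\maketitle

\begin{abstract}
Farhadi, Hajiaghayi, and Mahdavi recently showed that one pass over a
random-order stream suffices to find a $(1-\epsilon)$-approximate
maximum-weight matching. Their algorithm is randomized and uses
$O_\epsilon(n\log^{C_\epsilon}n)$ bits, with unspecified dependence on
$\epsilon$. We give a deterministic one-pass algorithm that uses
$f(\epsilon)\,n\log n$ bits, which is optimal in $n$. Here $f(\epsilon)$
is a tower of twos of height $O(1/\epsilon)$. The algorithm works on
general graphs. Arbitrary rational weights add only the space needed
to process a single weight.

We also prove that a tower is necessary. Even on unweighted bipartite
graphs, and for all large $n$, every one-pass algorithm needs $n$ times
a tower of height $\Omega(\log(1/\epsilon))$ bits. The previous lower
bound was roughly exponential in $1/\epsilon$. It follows that the
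smallest error attainable in semi-streaming space lies between
$2^{-O(\log^*n)}$ and $O(1/\log^*n)$.
\end{abstract}

\section{Introduction}
A \emph{one-pass semi-streaming} algorithm~\cite{fkmsz} reads the edges
of an $n$-vertex graph once and keeps $n\cdot\poly\log n$ bits. How well
it can approximate a maximum matching depends on the order of the
edges. In adversarial order the greedy ratio $1/2$ is best
possible~\cite{ajx}. In \emph{uniformly random order}, Farhadi,
Hajiaghayi, and Mahdavi~\cite{fhm} obtained the ratio $1-\epsilon$ for
every fixed $\epsilon>0$, even for weighted general graphs. With failure
probability $\delta$, their randomized algorithm uses
\[
   O_\epsilon\big(n\Lambda^{C_\epsilon}(B+\Lambda)\big)\text{ bits},
   \qquad \Lambda=1+\log(2n/\delta),
\]
where $B$ bounds the bit length of the numerators and denominators of
the weights. The exponent $C_\epsilon$ and the hidden constant are not
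made explicit. In the other direction, Assadi and Behnezhad~\cite{ab}
ruled out space $\exp(\epsilon^{-0.99})\cdot n\cdot\poly\log n$. This
leaves the following question.
\begin{quote}
\emph{How much space, as a function of $n$ and of $\epsilon$, does a
one-pass $(1-\epsilon)$-approximation need in random order?}
\end{quote}
We show that the answer is a linear number of words, with a constant
that grows as a tower. Let $\tow(0)=1$ and $\tow(k+1)=2^{\tow(k)}$,
rounding real arguments down, and let $\log^*n$ be the least $k$ with
$\tow(k)\ge n$. We write $\nu_w(G)$ for the largest weight of a matching
in $G$ and $\nu(G)$ for the largest size.

\begin{theorem}[Main result]\label{thm:main}
For all $0<\epsilon,\delta<1$ there is a deterministic one-pass
algorithm with the following guarantee. Given the edges of a simple
graph $G$ on $[n]$, $n\ge2$, with positive rational weights, it returns a
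matching of weight at least $(1-\epsilon)\nu_w(G)$ for all but a
$\delta$ fraction of the edge orders. On every order it uses at most
\[
   \tow\big(O(1/\epsilon)\big)\cdot\big((n+\Lambda^3)\log n+B\big)
\]
bits. It is told neither the number of edges nor the range of the
weights, and it runs in polynomial time for fixed $\epsilon$.
\end{theorem}

For word-sized weights the space is $O_\epsilon(n\log n)$ bits, even
with failure probability $2^{-n^{1/3}}$. This is optimal for fixed
$\epsilon$: when $G$ is a random perfect matching, the output alone
carries $\Omega_\epsilon(n\log n)$ bits. The tower cannot be replaced by
any elementary function of $1/\epsilon$.

\begin{theorem}[Lower bound]\label{thm:lower}
There is an absolute constant $c>0$ such that the following holds for
$0<\epsilon\le c$ and $n\ge1/c$. Suppose that a randomized one-pass
algorithm finds a $(1-\epsilon)$-approximate maximum matching, with
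probability at least $2/3$, in every $n$-vertex unweighted bipartite
graph presented in random order. Then it uses at least
\[
   n\cdot\min\big\{\tow\big(c\log(1/\epsilon)\big),\ n^{c/\log\log n}\big\}
   \quad\text{bits}.
\]
\end{theorem}

In particular, in any space bound of the form
$f(\epsilon)\,n(\log n)^{f(\epsilon)}$, including that of~\cite{fhm}, $f$
is at least a tower of height $\Omega(\log(1/\epsilon))$. The two
theorems also place the smallest error attainable in semi-streaming
space between $2^{-O(\log^*n)}$ and $O(1/\log^*n)$. We do not determine
the height of the tower; the gap between $\log(1/\epsilon)$ and
$1/\epsilon$ remains open.

\subsection{Related work}
\paragraph{One pass, adversarial order.}
Goel, Kapralov, and Khanna~\cite{gkk} based their lower bound for
matching on graphs made of many large induced matchings, known as
Ruzsa--Szemer\'edi graphs. This line of work ended with the theorem of
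Assadi, Jiang, and Xiang~\cite{ajx} that no fixed ratio above $1/2$ is
attainable in semi-streaming space.

\paragraph{One pass, random order.}
The ratio $1/2$ was first exceeded by Konrad, Magniez, and
Mathieu~\cite{kmm}. Bernstein~\cite{bernstein} reached $2/3-\epsilon$,
Assadi and Behnezhad~\cite{ab} went slightly beyond $2/3$, and Hashemi
and Wrzos-Kaminska~\cite{hw} reached $2/3-\epsilon$ with weights. The
closest earlier algorithm is the approximation scheme of~\cite{fhm}.
The closest earlier lower bound is that of~\cite{ab}, which gives space
$n^{1+\Omega(1/\log\log n)}$ for $\epsilon=\Theta(1/\log n)$.
Theorem~\ref{thm:lower} gives the same space already for
$\epsilon=2^{-\Theta(\log^*n)}$.

\paragraph{Multiple passes.}
In adversarial order, $O(\epsilon^{-2}\log(1/\epsilon))$ passes suffice
for a weighted $(1-\epsilon)$-approximation~\cite{chen}, and
$\Omega(\log(1/\epsilon))$ passes are necessary~\cite{lnns}.

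\paragraph{Tools.}
Our proofs use no result of~\cite{fhm}, but the algorithm owes several
ideas to that paper: rules that select future edges, prices defined
locally on a partly unseen graph, a quadratic penalty as a potential,
retiring a vertex by its estimated number of eligible neighbors, and
Chebyshev polynomials for the estimates. Such polynomials were used
earlier for support-size estimation~\cite{wy}. Building a bounded-degree
graph on a prefix and keeping the later edges that it fails to cover is
Bernstein's method~\cite{bernstein}. Discarding one scale by averaging,
and rounding small fractional values without odd-set constraints, come
from stochastic matching~\cite{bdh}. We also use the weight classes of
Gupta and Peng~\cite{gp} and a variant of the streaming kernel
of~\cite{cchm}.

The lower bound ends with the reduction of~\cite{ab}, in which parity
gadgets hide an induced matching. Our contribution is a gadget that
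hides far better. Its construction uses bounded
indistinguishability~\cite{bivw}, a smoothed form of the
Ruzsa--Szemer\'edi graphs of Fischer et al.~\cite{flnrrs}, and an
alternation of composition and gap amplification in the spirit of
Dinur~\cite{dinur}. Graphs that a small sample cannot tell apart also
underlie the lower bound of~\cite{kmnt} for estimating matching size.

\subsection{Technical overview}
\paragraph{The framework.}
Assume for now that the weights are integers in $[1,W]$ and that the
stream length is known. As in~\cite{fhm}, the algorithm spends a short
prefix on fixing rules that select future edges. The selected graph $H$
is sparse, but most of it has not arrived when the next rule must be
chosen.

\paragraph{Idea 1: Which unseen edges must we reason about?}
We work in $O(1/\epsilon)$ stages. A stage reasons only about the graph
$H$ selected before it began. Its new rules are used for one purpose:
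they certify that the edges they reject are not needed. This ignores the
optimum edges that the stage itself selects, but in some stage those
carry only an $O(\epsilon)$ fraction of the weight. Within a stage we
define a local gradient ascent on fractional matchings. Each new edge
receives only a tiny value, so odd-set constraints are needed only
inside $H$. General graphs therefore need no separate reduction.

\paragraph{Idea 2: How do we find useful edges without knowing the prices?}
The ascent needs edges whose weight exceeds the prices of their
endpoints. We make one \emph{node} for each vertex and each guessed
upper bound on its price, and build a greedy bounded-degree graph on the
nodes. Only afterwards do we estimate, from a fresh sample, how many
neighbors of each node guessed correctly. Nodes with many such neighbors
are retired, and we repeat. A constant number of repetitions suffices.
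This replaces the $\Theta(\log n)$ degree scales of~\cite{fhm}.

\paragraph{Idea 3: How can a sample answer queries about unseen edges?}
A price is computed by a constant number of queries for the edges of $H$
at a vertex. From a sample of those edges we form a bounded
\emph{signed} combination of answers whose mean is almost the true
answer, whatever the degree. Multiplying these combinations along the
computation gives a bounded and nearly unbiased estimator.

\paragraph{Removing the assumptions.}
Only $O_\epsilon(1)$ guesses of the stream length need to be alive at
once. A weight class is dropped when heavier classes hold a large enough
matching, which makes the sizes of the remaining classes sum to $O(n)$.
The random bits are read from the order of the stream.

\paragraph{Why a tower is necessary.}
Consider a gadget whose hidden state decides whether some vertices are
available for matching, and suppose that half of its edges reveal the
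state with probability $q$. We use $K\le q^{-1/2}$ such gadgets to select
a vertex set $F$ in a fixed $K$-vertex graph. If the matching number on
$F$ encodes a bit about which fewer than $t$ vertices say nothing, we
get a new gadget with $q'\le q^{t/2}$. The new gadget is a constant
factor more expensive. We construct such graphs with
$t\ge\exp((\log K)^{\Omega(1)})$, so that $\Theta(\log(1/\epsilon))$
repetitions produce a tower.

\paragraph{The algorithm in one page.}
Algorithm~\ref{alg:overview} outlines the case of bounded weights.

\begin{algobox}[!tb]
\small
\textbf{Input:} a random-order stream of known length with weights in
$\{1,\dots,W\}$; accuracy $\eta$.
\begin{enumerate}[leftmargin=1.6em,itemsep=2pt,topsep=3pt]
\item \textbf{Stages.} Repeat $1/\eta$ times. Let $H$ be the graph
selected so far and let $S=\varnothing$. In each of a constant number of
rounds:
\begin{enumerate}[label=(\alph*),itemsep=1pt,topsep=1pt]
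\item Let $y$ be the prices obtained by running the ascent of
Section~\ref{sec:stage} on $H$ and $S$. The algorithm knows the local
rule that defines $y$, but not its values.
\item Run Algorithm~\ref{alg:search} for $y$. It fixes new selection
rules and returns some edges, which are added to $S$.
\end{enumerate}
\item \textbf{Every arrival.} Store the edge if an existing rule selects it.
\item \textbf{Output.} Return a maximum-weight matching of the stored edges.
\end{enumerate}
\caption{The algorithm for bounded weights (overview).}
\label{alg:overview}
\end{algobox}

\subsection{Organization}
Section~\ref{sec:prelim} sets up notation. Section~\ref{sec:bounded}
states the search lemma and derives the case of bounded weights from it.
Section~\ref{sec:search} proves the search lemma from an estimate
established in Section~\ref{sec:estimation}.
Section~\ref{sec:implementation} finishes the proof of
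Theorem~\ref{thm:main}. Section~\ref{sec:lower} proves
Theorem~\ref{thm:lower} and can be read on its own.

\section{Preliminaries}\label{sec:prelim}
\paragraph{Graphs and matchings.}
Subgraphs are treated as edge sets. Put $r=\nu(G)$ and $\omega=\nu_w(G)$,
and assume $r\ge1$. Since $G$ has a vertex cover of size at most $2r$,
a subgraph of maximum degree $\Delta$ has at most $2r\Delta$ edges. By
Edmonds's theorem~\cite{edmonds}, a nonnegative vector on the edges is a
convex combination of matchings if and only if it has mass at most $1$
at each vertex and at most $(|O|-1)/2$ inside each odd vertex set $O$.

\paragraph{Notation and probability.}
Logarithms are binary, a word has $O(\log n)$ bits, and
$[z]_+=\max\{z,0\}$. We use the inequalities of Chernoff, Hoeffding
(also for sampling without replacement), and McDiarmid.

In Sections~\ref{sec:prelim}--\ref{sec:estimation} the stream length is
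known and the weights are integers in $[1,W]$, so $r\le\omega\le Wr$.
We fix an integer $1/\eta\ge2$, assume $W\le\eta^{-1/\eta}$, and set
\[
 \alpha=\frac{\eta}{18W},\qquad \Pi=\{0,\alpha,2\alpha,\dots,W\},\qquad
 \ell=\frac{66|\Pi|}{\alpha},\qquad \theta=\frac1\ell .
\]

\subsection{Batches}\label{sec:batches}
When $m'$ edges remain, a \emph{batch of rate $p$} consists of the next
$\Bin(m',p)$ edges. Given the history, each unseen edge lies in the
batch independently with probability $p$, and the batch is in uniformly
random order. All rates are fixed in advance.

We analyze this model, but the actual algorithm replaces each binomial
draw by its most likely value $\lfloor(m'+1)p\rfloor$. With $j$ batches,
this amounts to conditioning on an event that is independent of the
order and has probability at least $n^{-2j}$. It therefore multiplies
the failure probability by at most $n^{2j}$.

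\subsection{Selection rules}
A \emph{selection rule} is a deterministic test, and every later edge
that passes it is stored. The \emph{selected graph} consists of the
stored edges and the unseen edges that pass an existing rule. It is
determined by $G$ and the history, and it only grows.

\subsection{Stages and local functions}\label{sec:local}
Throughout a stage, $H$ is the selected graph at the start of the stage,
and $A\ge1/\alpha$ is an integer fixed in advance with $|H|\le Ar$. A
number is \emph{moderate} if it is at most the result of applying
$z\mapsto2^z$ to $A$ an absolute constant number of times. An event holds
with \emph{overwhelming probability} if it fails with probability at
most $Ce^{-r/C}$ for a moderate $C$. A procedure is \emph{cheap} if it
runs in polynomial time and uses $Cr$ words and $Cr$ random bits for a
moderate $C$, not counting the edges stored by rules.

Let $d=A/\alpha$, and let $H_0$ consist of the edges of $H$ whose
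endpoints both have degree at most $d$ in $H$. At most $2\alpha r$
vertices have larger degree. The stage also keeps a graph $S$ of stored,
labeled edges outside $H$, whose maximum degree is at most a moderate
$\Delta$. A function on the vertices is \emph{local} if its value at $v$
can be computed, in moderate time, from the ball of radius $R$ around
$v$ in $H_0\cup S$, including weights and labels. Here $R$ is moderate.
The same $\Delta$ and $R$ serve for the whole stage.

\section{Matching with bounded integer weights}\label{sec:bounded}
We state the search lemma, define a potential, and use the two to
analyze a stage. Theorem~\ref{thm:bounded} then follows by averaging
over the stages.

\subsection{The search lemma}
Given prices $y_v\ge0$, the \emph{deficit} of an edge $uv$ is
$w_{uv}-y_u-y_v$. The search either finds many edges of positive deficit
or ensures that the rejected edges of large deficit have a small cover.
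The algorithm never learns which case occurred.

\begin{lemma}[Search lemma]\label{lem:search}
Let $y\ge0$ be a local function with at most $8r$ positive values, and
let $1/\tau$ be moderate. A cheap procedure reads a moderate number of
batches of total rate at most $\tau$, fixes some selection rules, and
returns a set $N$ of newly arrived, stored edges outside $H$, with
maximum degree at most $\ell|\Pi|$. Let $N^+$ be the set of edges of $N$
with deficit above $\alpha$. With overwhelming probability:
\begin{enumerate}[label=(\roman*),itemsep=1pt,topsep=3pt]
\item the selected graph grows by at most $Cr$ edges, for a moderate $C$;
\item some set of at most $32\ell|N^+|+\alpha r$ vertices covers all
edges of deficit above $3\alpha$ that are unseen and unselected at the
end of the call.
\end{enumerate}
\end{lemma}

\subsection{A potential on fractional matchings}
We use two kinds of constraints $x(E_c)\le b_c$. For each vertex $v$,
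$E_v$ is the set of edges of $G$ at $v$, and $b_v=1$. For each odd set
$O$ with $3\le|O|\le1/\alpha$ and $H_0[O]$ connected, $E_O=H_0[O]$ and
$b_O=(|O|-1)/2$. For a vector $x\ge0$ on the edges of $G$, put
\[
 \Psi(x)=w\cdot x-\frac W\alpha\sum_c\big[x(E_c)-b_c\big]_+^2,\qquad
 y_v=\frac{2W}\alpha\big[x(E_v)-1\big]_+ .
\]
The function $\Psi$ is concave and differentiable, and
$\Psi(\mathbf1_Q)=w(Q)$ for each matching $Q$. For $e\notin H_0$, the
derivative $\partial_e\Psi$ is the deficit of $e$ at the prices $y$.

\begin{lemma}[Rounding]\label{lem:round}
If $x_e\le\alpha^2$ for all $e\notin H_0$, then the support of $x$
contains a matching of weight at least $\Psi(x)/(1+\alpha)^2$.
\end{lemma}
\begin{proof}
For each constraint that $x$ exceeds by $z>\alpha$, remove at most $z$
mass from $E_c$ to satisfy it. This costs at most $Wz\le Wz^2/\alpha$.
We obtain $x'\le x$ with $w\cdot x'\ge\Psi(x)$ and
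$x'(E_c)\le(1+\alpha)b_c$ for all $c$.

Let $O$ be any odd set. If $|O|>1/\alpha$, the vertex constraints bound
the mass inside $O$ by $(1+\alpha)|O|/2\le(1+\alpha)^2(|O|-1)/2$.
Otherwise each component $O'$ of $H_0[O]$ has mass at most
$(1+\alpha)\lfloor|O'|/2\rfloor$ on edges of $H_0$, and the other edges
inside $O$ have mass at most $\alpha^2\binom{|O|}2\le\alpha(|O|-1)/2$.
Hence $x'/(1+\alpha)^2$ satisfies Edmonds's conditions.
\end{proof}

\subsection{One stage}\label{sec:stage}
\begin{lemma}[One stage]\label{lem:stage}
A cheap procedure reads a moderate number of batches of total rate at
most $\alpha^2$ and enlarges the selected graph from $H$ to $H^+$. With
overwhelming probability, $|H^+|\le A^+r$ for a moderate $A^+$, and
\[
   w(Q)\le\nu_w(H^+)+16\alpha Wr
\]
for every matching $Q$ that avoids $H^+\setminus H$ and is unseen at the
end of the stage.
\end{lemma}

\begin{proof}
An edge lies in at most $c_0=2+(d+1)^{2/\alpha}$ constraints, because a
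connected set of at most $1/\alpha$ vertices is traced by a walk of
length at most $2/\alpha$ from any of its vertices. Put
\[
 s_0=d+\ell|\Pi|+2,\qquad \Theta=\frac{32Wc_0s_0}{\alpha^2},\qquad
 \sigma=\frac{\alpha^2}{\Theta},\qquad T=\frac{8W\Theta}{\alpha^2\sigma}.
\]
The numbers $\Theta$, $1/\sigma$, and $T$ are moderate integers.

\paragraph{Step 1: the ascent.}
Start with $x=0$ and $S=\varnothing$, and perform $T$ rounds. In each,
apply Lemma~\ref{lem:search} to the current prices with
$\tau=\alpha^2/T$. Add the returned set $N$ to $S$, labeled by the
round. Then update all coordinates at once:
\[
 x_e\leftarrow
 \begin{cases}
  x_e+\sigma&\text{if $e\in H_0\cup N$ and $\partial_e\Psi(x)>\alpha$},\\
  (1-\sigma)x_e&\text{if $\partial_e\Psi(x)<-\alpha$},\\
  x_e&\text{otherwise}.
 \end{cases}
\]
The algorithm stores $S$ but not $x$. An update at $e$ looks only within
distance $1/\alpha+1$ of $e$ in $H_0\cup S$. The prices are therefore
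local, with $\Delta=T\ell|\Pi|$ and $R=T(1/\alpha+2)$.

An edge at $v$ increases only if $y_v<W$, that is, only if
$x(E_v)<1+\alpha/2$. One round adds at most $\sigma s_0\le1/2$ at $v$.
Thus $x(E_v)\le2$ always holds. It follows that $\|x\|_1\le4r$ and that
at most $8r$ prices are positive, as Lemma~\ref{lem:search} requires.
It also follows that $|\partial_e\Psi|\le\Theta$. An edge outside $H_0$
increases at most once, so Lemma~\ref{lem:round} applies to every iterate.

Assume from now on that all $T$ searches succeed. This gives the bound
on $|H^+|$.

\paragraph{Step 2: some round moves little.}
A round changes each $x(E_c)$ by at most $\sigma s_0/\alpha$. Along the
segment from $x$ to its successor $x'$, each derivative therefore changes
by at most $\Theta\sigma\le\alpha/2$. Hence
$\Psi(x')-\Psi(x)\ge(\alpha/2)\|x'-x\|_1$. Since $\Psi(0)=0$ and
$\Psi\le4Wr$ on all iterates, some round has
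\[
   \|x'-x\|_1\le\frac{8Wr}{\alpha T}=\frac{\sigma\alpha r}{\Theta}.
\]
Fix this round and its starting vector $x$. At most $\alpha r/\Theta$
edges increase in it, and the edges with $\partial_e\Psi(x)<-\alpha$ have
total mass at most $\alpha r/\Theta$. In particular
$32\ell|N^+|\le\alpha r$, and
\[
   -\nabla\Psi(x)\cdot x\le\alpha\|x\|_1+\alpha r\le5\alpha r .
\]

\paragraph{Step 3: comparison with $Q$.}
Remove three kinds of edges from $Q$. At most $2\alpha r$ lie in
$H\setminus H_0$. At most $\alpha r$ lie in $H_0$ and have derivative
above $\alpha$. By Lemma~\ref{lem:search}(ii), at most $2\alpha r$ lie
outside $H^+$ and have derivative above $3\alpha$. Every edge of the
remaining matching $Q'$ has derivative at most $3\alpha$. By concavity,
\[
 w(Q')=\Psi(\mathbf1_{Q'})
 \le\Psi(x)+\nabla\Psi(x)\cdot(\mathbf1_{Q'}-x)\le\Psi(x)+8\alpha r .
\]
Finally $w(Q)\le w(Q')+5\alpha Wr$, and Lemma~\ref{lem:round} gives
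$\Psi(x)\le\nu_w(H^+)+3\alpha Wr$.
\end{proof}

\subsection{Averaging over the stages}
\begin{theorem}[Bounded weights and known length]\label{thm:bounded}
There are an integer $f=\tow(O(1/\eta))$ and a polynomial-time one-pass
algorithm that, except with probability $n^fe^{-r/f}$, uses at most $fr$
words and $fr$ random bits and returns a matching of weight at least
$(1-2\eta)\omega$.
\end{theorem}
\begin{proof}
Run $1/\eta$ stages, starting with $H=\varnothing$ and $A=1/\alpha$ and
passing from $A$ to $A^+\ge A$. Each stage costs a constant number of
exponentials, so all parameters are at most $\tow(O(1/\eta))$.

Fix an optimum matching $P$. The batches have total rate at most
$\alpha$, so they contain at most $2\alpha r$ edges of $P$, except with
probability $e^{-\alpha r/3}$. The sets $H^+\setminus H$ of different
stages are disjoint. In some stage, therefore, this set contains at
most $\eta\omega$ of the weight of $P$. Delete from $P$ the edges in this
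set and in the batches, and apply Lemma~\ref{lem:stage} to what remains.
The final selected graph has a matching of weight at least
$(1-\eta)\omega-18\alpha Wr\ge(1-2\eta)\omega$.

This graph is in memory when the stream ends, and Edmonds's algorithm
solves it in polynomial time and linear space. The factor $n^f$ pays for
the union bound and for fixing the batch sizes
(Section~\ref{sec:batches}).
\end{proof}

\section{Searching with unknown prices}\label{sec:search}
\paragraph{Nodes and links.}
A \emph{node} is a pair $(v,\pi)\in[n]\times\Pi$. It is \emph{true} if
$y_v\le\pi$ and \emph{false} otherwise, so at most $8|\Pi|r$ nodes are
false. A \emph{link} of an edge $uv\notin H$ is a pair of nodes
$\{(u,\pi),(v,\pi')\}$ with $\pi+\pi'<w_{uv}-\alpha$. A link is true if
both its nodes are. An edge with a true link has deficit above $\alpha$.
Conversely, an edge outside $H$ with deficit above $3\alpha$ has a true
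link, obtained by rounding both prices up to $\Pi$.

We cannot tell which nodes are true, but we can estimate averages. The
following statement is proved in Section~\ref{sec:estimation}.

\begin{proposition}[Counting true neighbors]\label{prop:estimate}
Let $1/\tau'$ be moderate. There is a moderate power of two $L$,
depending only on $A,\alpha,W,\Delta,R,\tau'$, with the following
property. Let $\calL$ be a stored graph on the nodes, with maximum degree
at most $L$ and at most $2|\Pi|Lr$ edges. Let $g(\na)$ be the number of
true neighbors of the node $\na$ in $\calL$, divided by $L$. A cheap
procedure reads a moderate number of batches of total rate at most
$\tau'$ and computes estimates $\widehat g$, equal to zero at isolated
nodes. With overwhelming probability,
$|\widehat g(\na)-g(\na)|\le\theta$ for all but $\theta^2r$ nodes.
\end{proposition}

\subsection{The search procedure}
Let $\tau'$ be the largest power of $1/2$ that is at most
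$\tau/(2\ell)$, and take $L$ from Proposition~\ref{prop:estimate}.
Algorithm~\ref{alg:search} gives the procedure. In one phase each vertex
meets at most $|\Pi|L$ accepted edges, so $|\calL_i|\le m_0:=2|\Pi|Lr$.
A rule is described by the list of nodes that are not open, and each of
these meets a stored link. The procedure is therefore cheap. The kept
links of a phase are disjoint, so $N$ has maximum degree at most
$\ell|\Pi|$.

\begin{algobox}[!tb]
\small
Initially no node is retired. For phases $i=1,\dots,\ell$:
\begin{enumerate}[label=(\roman*),leftmargin=2.4em,itemsep=2pt,topsep=3pt]
\item \emph{Build.} Start with $\calL_i=\varnothing$. A node is
\emph{full} if its degree in $\calL_i$ is $L$, and \emph{open} if it is
neither full nor retired. Read a batch of rate $\tau'$. Whenever an edge
has a link with two open nodes, \emph{accept} it: store the edge and add
one such link to $\calL_i$.
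\item \emph{Select.} Fix the rule that selects each later edge having a
link whose two nodes are open now.
\item \emph{Retire.} Apply Proposition~\ref{prop:estimate} to $\calL_i$,
and retire every node with $\widehat g_i(\na)\ge2\theta$.
\item \emph{Thin.} Mark each link of $\calL_i$ independently with
probability $1/(4L)$. \emph{Keep} a marked link if it shares no node with
another marked link of $\calL_i$.
\end{enumerate}
Return the set $N$ of edges whose links were kept.
\caption{The search procedure.}
\label{alg:search}
\end{algobox}

\subsection{Proof of the search lemma}
\begin{proof}[Proof of Lemma~\ref{lem:search}]
We bound the size of the selected graph and then construct the cover.

\paragraph{Part 1: the number of selected edges.}
Generate the batch of step~(i) by scanning all unseen edges in random
order and tossing a coin of bias $\tau'$ for each. Call an edge
\emph{available} if it has a link with two open nodes at its turn. Each
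available edge is accepted with probability $\tau'$, and at most $m_0$
are accepted. The probability that more than $2m_0/\tau'$ are available
is thus at most $\Pr[\Bin(2m_0/\tau',\tau')\le m_0]\le e^{-m_0/4}$. Nodes
do not reopen within a phase, so every edge selected by its rule was
available. This proves~(i).

\paragraph{Part 2: the cover.}
Assume that all $\ell$ estimates succeed. Let $Z_i$ be the number of true
links in $\calL_i$ divided by $L$, and let $Z=\sum_iZ_i$. The sum of
$g_i$ over the true nodes is $2Z_i$. A node retired in phase $i$ has
$g_i\ge\theta$ or an inaccurate estimate. Hence at most $2\ell Z+\theta r$
true nodes are ever retired.

Choose a phase $i$ in which at most $8\theta|\Pi|r$ false nodes are
retired. Every other false node with an accurate estimate has
$g_i\le3\theta$, and $g_i\le1$ always. A full true node contributes
exactly $1$ to $\sum_\na g_i(\na)$. The number of full true nodes in this
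phase is therefore at most
\[
 \sum_\na g_i(\na)\le2Z_i+8\theta|\Pi|r+3\theta\cdot8|\Pi|r+\theta^2r .
\]
An unseen, unselected edge of deficit above $3\alpha$ has a true link.
The rule of phase $i$ rejects the edge, so one node of this link was
retired or full. The vertices underlying the true nodes just counted
thus cover all such edges. There are at most $4\ell Z+34\theta|\Pi|r$ of
them.

\paragraph{Part 3: thinning.}
Each link is kept with probability at least $1/(8L)$, so the expected
number of kept true links is at least $Z/8$. There are at most $\ell m_0$
marks, and changing one changes this number by at most two. By
McDiarmid's inequality, $|N^+|\ge Z/8-\theta^2r$ with overwhelming
probability. The cover then has size at most
$32\ell|N^+|+66\theta|\Pi|r=32\ell|N^+|+\alpha r$.
\end{proof}

\section{Estimating local functions}\label{sec:estimation}
A \emph{probe} at a vertex concerns the set $E$ of its edges in $H$. The
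correct answer is $E$ if $|E|\le d$, and a symbol $\bot$ otherwise. We
first simulate one probe from a sample and then a whole local
computation.

\subsection{Simulating a probe}
\begin{lemma}[Signed answers]\label{lem:probe}
Let $0<p,\xi\le1/2$. There are $j_0$ and $C$, with $j_0$ and $\log C$
polynomially bounded in $d$, $1/p$, and $\log(1/\xi)$, and an explicit map
from finite sets $\widehat E$ to real vectors $\lambda$ indexed by $\bot$
and the subsets of $\widehat E$ of size at most $d$, such that:
\begin{enumerate}[label=(\roman*),itemsep=1pt,topsep=3pt]
\item $\|\lambda\|_1\le C$, and $\lambda$ is the unit vector at $\bot$
whenever $|\widehat E|>j_0$;
\item if $\widehat E$ contains each element of a finite set $E$
independently with probability $p$, then $\E\lambda$ is within
$\ell_1$-distance $\xi$ of the unit vector at the correct answer for $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
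Let $h$ be the least integer with $2(d+1)(3/p)^{d+1}4^{-h}\le\xi$, and
let $s=\lceil32h/p\rceil$. With $T_s$ the Chebyshev polynomial of degree
$s$, define the polynomial
\[
   P(z)=\left(\frac{1-T_s(1-8z/s^2)}{8z}\right)^{h}.
\]
Since $T_s(1)=1$ and $T_s'(1)=s^2$, we have $P(0)=1$. Recall that
$|T_s(u)|\le1$ for $|u|\le1$ and $|T_s(u)|\le(2|u|)^s$ otherwise. For
$z\ge1$ this gives $|T_s(1-8z/s^2)|\le e^{16z/s}$, and hence
$|P(z)|\le4^{-h}e^{pz/2}$.

Write $P(z)=\sum_{j\le hs}c_j\binom zj$. Put $q(j)=c_j((1-p)/p)^j$, with
$q(j)=0$ for $j>hs$. Then $\E\,q(\Bin(z,p))=(1-p)^zP(z)$. The coefficient
$c_j$ is the $j$th finite difference of $P$ at zero, so $|c_j|\le4^j$.
Define
\[
 \lambda(E')=p^{-|E'|}\,q(|\widehat E|-|E'|)\quad
 (E'\subseteq\widehat E,\ |E'|\le d),\qquad
 \lambda(\bot)=1-\sum_{E'}\lambda(E').
\]
Property~(i) holds with $j_0=d+hs$.

For $E'\subseteq E$ and $z=|E|-|E'|$ we have
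$\E\lambda(E')=(1-p)^zP(z)$. This equals $1$ when $E'=E$, and otherwise
has absolute value at most $4^{-h}e^{-pz/2}$. The sets $E'$ of size $j$
number $\binom{z+j}j$, and
\[
 \binom{z+j}{j}e^{-pz/2}\le(1-e^{-p/2})^{-j-1}\le(3/p)^{j+1}.
\]
The total error on the sets $E'$ is thus at most $\xi/2$, and the error
at $\bot$ is no larger.
\end{proof}

\subsection{Counting true neighbors}
\begin{proof}[Proof of Proposition~\ref{prop:estimate}]
Let $\phi(\nb)\in\{0,1\}$ indicate that the node $\nb=(v,\pi)$ is true.
It can be computed by exploring the ball of radius $R$ around $v$. To
list the edges of $H_0$ at a vertex, probe it, probe the other endpoint
of each returned edge, and drop the edge if that answer is $\bot$. We pad
this computation to exactly $k=(d+1)(d+\Delta+1)^R$ probes by repeating
the first probe, and let it output zero on inconsistent answers. Let $p$
be the largest power of $1/2$ with $2kp\le\tau'$. Take $j_0$ and $C$ from
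Lemma~\ref{lem:probe} with $\xi=\theta/(8k)$.

\paragraph{Step 1: the samples.}
Read $2k$ batches of rate $p$. Each gives an indicator for every edge of
$H$. For an edge unseen before the batch, it records whether the edge
arrives in the batch. An edge seen earlier is in memory, and we toss a
fresh coin of bias $p$ for it. Given the past these indicators are
independent with mean $p$, so all $2k|H|$ of them are independent. An
edge joins the $j$th sample of its smaller endpoint according to batch
$2j-1$, and that of its larger endpoint according to batch $2j$. Every
vertex now has $k$ samples of its edges in $H$, all mutually independent.

\paragraph{Step 2: the estimator.}
Consider all sequences of answers to the $k$ probes. Weight the $j$th
answer by Lemma~\ref{lem:probe}, applied to the $j$th sample of the
probed vertex. Let $\widehat\phi(\nb)$ be the sum, over all sequences, of
the product of the weights times the output. Let $\widehat g(\na)$ be the
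sum of $\widehat\phi$ over the neighbors of $\na$, divided by $L$. This
is cheap to compute.

For the analysis, fix a threshold $D\ge2j_0/p$. Define $\widetilde\phi$
and $\widetilde g$ in the same way, except that a probe at a vertex of
degree above $D$ in $H$ always returns $\bot$, its correct answer. Both
$|\widehat\phi|$ and $|\widetilde\phi|$ are at most $C^k$. Different
probes use independent samples, so in the expectation each weight may be
replaced by its mean. Replacing these means by unit vectors one probe at
a time gives
$|\E\widetilde\phi(\nb)-\phi(\nb)|\le(1+\xi)^k-1\le\theta/4$. Hence
\begin{equation}\label{eq:bias}
   |\E\widetilde g(\na)-g(\na)|\le\theta/4\qquad\text{for every node }\na .
\end{equation}

Let $G_D$ consist of $S$ and the edges of $H$ whose endpoints both have
degree at most $D$ in $H$. Its balls of radius $R+1$ have at most
$V_D=(D+\Delta+1)^{R+1}$ vertices. On every sequence of nonzero weight,
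the exploration defining $\widetilde\phi(v,\pi)$ moves only along edges
of $G_D$. It thus reads samples only within distance $R+1$ of $v$ in
$G_D$.

\paragraph{Step 3: vertices of very high degree.}
Call a vertex \emph{misread} if its degree $z$ in $H$ exceeds $D$ but one
of its samples has size at most $j_0$. These events are independent and
have probability at most $ke^{-pz/8}$. Let $X$ be the total degree of the
misread vertices, and put $\zeta=2Ake^{-pD/16}$. At most $2Ar$ vertices
meet $H$, so $\E e^{pX/16}\le e^{\zeta r}$. Hence $X\le32\zeta r/p$,
except with probability $e^{-\zeta r}$.

If $\widehat\phi(v,\pi)\ne\widetilde\phi(v,\pi)$, then a misread vertex or
one of its neighbors in $H$ lies within distance $R$ of $v$ in $G_D$.
This happens for at most $2|\Pi|V_DX$ nodes, each with at most $L$
neighbors in $\calL$. Therefore
\[
 \sum_\na|\widehat g(\na)-\widetilde g(\na)|\le4C^k|\Pi|V_D\cdot32\zeta r/p .
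\]
Here $V_D$ is polynomial in $D$, $\zeta$ decays exponentially in $D$, and
the other factors do not depend on $D$. A moderate $D$ makes the right
side at most $\theta^3r/4$, and then $1/\zeta$ is moderate too. With
overwhelming probability, $|\widehat g-\widetilde g|\le\theta/2$ at all
but $\theta^2r/2$ nodes.

\paragraph{Step 4: concentration.}
Each $\widetilde\phi(\nb)$ is correlated with at most $|\Pi|V_D^2$ of these
variables. So
\[
 \sum_\na\operatorname{Var}\widetilde g(\na)
 \le\sum_\na\frac{\deg_\calL(\na)\,|\Pi|V_D^2C^{2k}}{L^2}
 \le\frac{4|\Pi|^2V_D^2C^{2k}}{L}\,r .
\]
None of the parameters chosen so far depends on $L$. By Chebyshev's
inequality, a moderate $L$ makes the expected number of nodes with
$|\widetilde g-\E\widetilde g|>\theta/4$ at most $\theta^2r/4$. This number
is a function of the independent samples at no more than $2Ar$ vertices.
Changing the samples at one vertex changes it by at most $|\Pi|V_DL$. By
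McDiarmid's inequality it is at most $\theta^2r/2$ with overwhelming
probability. Combine this with Step~3 and~\eqref{eq:bias}.
\end{proof}

\section{Arbitrary weights and unknown stream length}\label{sec:implementation}
We now derive Theorem~\ref{thm:main} from Theorem~\ref{thm:bounded}. The
usual reductions for length and for weights each lose a factor of
$\log n$ in space. The versions below avoid this loss.

\subsection{Unknown stream length and no random bits}
The algorithm maintains a greedy maximal matching. Let $\rho$ denote its
current size.

\begin{lemma}\label{lem:length}
For integer weights in $[1,W]$ and unknown stream length, a deterministic
one-pass algorithm returns a matching of weight at least
$(1-3\eta)\omega$ with probability at least $1-\delta$. At every moment it
uses at most $\tow(O(1/\eta))\cdot(\rho+\Lambda^2)$ words.
\end{lemma}
\begin{proof}
Take $f$ from Theorem~\ref{thm:bounded}, and let
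$r_0=\lceil100f^2\Lambda/\alpha^2\rceil$.

\paragraph{Small matchings.}
While $\rho\le r_0$, keep an arriving edge if each endpoint has at most
$4r_0$ kept edges of the same weight. This takes $O(Wr_0^2)$ words. If
$\rho\le r_0$ at the end, the kept edges contain an optimum matching.
Indeed, a matching covers at most $4r_0$ vertices. A rejected edge of the
matching has an endpoint with $4r_0+1$ kept edges of the same weight, so
it can be exchanged for one that leads to an uncovered vertex. We may
now assume $r>r_0$.

\paragraph{The copies.}
Let $N_0=1$ and $N_{i+1}=\lceil(1+\alpha)N_i\rceil$. The copy for the
guess $N=N_i$ is created after $a=\lfloor\alpha N\rfloor$ edges and deleted
after $N_{i+1}$ edges. Only $O(\alpha^{-1}\log\alpha^{-1})$ copies are
alive at once. The \emph{window} of the copy consists of positions
$2a+1,\dots,N$. At its creation the copy fixes the budget
$\kappa=8f(\rho+1)/\alpha$.

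If $a<2\kappa$, it stores its window, which has at most $2\kappa/\alpha$
edges. Otherwise it obtains $\kappa$ bits by comparing the names of the
edges in positions $a+2j-1$ and $a+2j$, for $j\le\kappa$. Swapping such a
pair flips one bit and preserves the distribution of the stream. The
bits are therefore uniform and independent of the first $a$ edges and of
the window. With these bits the copy runs Theorem~\ref{thm:bounded} on
its window. It returns the empty matching if it needs more than $\kappa$
words or bits.

\paragraph{Correctness.}
When the stream ends after $m$ edges, use the largest guess $N\le m$.
Then $m\le(1+\alpha)N$, so at most $3\alpha m$ positions lie outside the
window, and $a\ge\alpha m/2$. Fix a matching of maximum weight and one of
maximum size. By Hoeffding's inequality, except with probability
$3e^{-\alpha^2r/8}$, each has at most $4\alpha r$ edges outside the window,
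and the second has at least $\alpha r/4$ edges in the first $a$ positions.
In that case $\kappa\ge fr$, and the window has matching number between
$r/2$ and $r$ and optimum at least $(1-\eta)\omega$. Given its edge set and
the first $a$ edges, the window is in uniformly random order. The total
failure probability is at most $3e^{-\alpha^2r/8}+n^fe^{-r/(2f)}\le\delta$.
\end{proof}

\subsection{Removing the weight bound}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $b$ be the least power of two with $b\ge8/\epsilon$. Put $\eta=1/b$ and
$W=b^b$, and fix an optimum matching $P$.

\paragraph{Blocks.}
Following~\cite{gp,fhm}, we run the procedure below for each offset
$i\in\{0,\dots,b-1\}$. For $j\in\mathbb Z$ let $a_j=b^{i+jb}$, and let
\emph{block} $j$ consist of the edges with weight in $[a_j,a_{j+1}/b)$.
Each edge lies outside all blocks for exactly one offset. For some offset
the blocks thus miss at most $\omega/b$ of the weight of $P$. Round the
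weights in block $j$ down to multiples of $a_j/b$. This loses at most a
$1/b$ fraction and gives integers in $[1,W]$ in that unit. Run
Lemma~\ref{lem:length} on each nonempty block, with failure probability
$\delta/(bn^2)$. Let $\rho_j$ be the current size of its greedy matching.

\paragraph{Dropping light blocks.}
As soon as $\rho_{j'}\ge n2^{-(j'-j-1)}$ for some $j'>j$, permanently drop
block $j$ and all lower blocks. In this case
$\omega\ge\rho_{j'}a_{j'}\ge na_{j+1}$. All dropped blocks together
therefore hold at most $\omega/(2b)$ of the weight of $P$. If $j$ is the
lowest nonempty live block, then $\rho_{j'}<n2^{-(j'-j-1)}$ for all $j'>j$.
So there are at most $2+\log n$ nonempty live blocks, and their sizes
$\rho_{j'}$ sum to at most $3n$. By Lemma~\ref{lem:length}, the total space
is $\tow(O(1/\epsilon))\cdot(n+\Lambda^3)$ words. We store only rounded
weights, one block index per offset, and differences of indices. The
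indices and the arithmetic on the current weight take $\poly(b)\cdot B$
further bits.

Dropping depends on the order, but a block that survives has seen all of
its edges. With probability at least $1-\delta$, every block would succeed
if it were run to the end. We assume this event.

\paragraph{Merging.}
Scan the block matchings from heaviest to lightest, taking each edge
whose endpoints are still free. A taken edge of rounded weight $w$
excludes at most two edges in the block $k$ levels below, each of weight
at most $w/b^k$. The merge thus retains at least a
$(1+2/(b-1))^{-1}\ge1-2/b$ fraction of the rounded weight. Return the
result of largest rounded weight over all offsets. Its weight is at least
\[
 \Big(1-\frac{3}{2b}\Big)\Big(1-\frac1b\Big)\Big(1-\frac3b\Big)
 \Big(1-\frac2b\Big)\omega\ \ge\ (1-\epsilon)\omega .\qedhere
\]
\end{proof}

\section{A tower-type lower bound}\label{sec:lower}
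All graphs in this section are unweighted and bipartite, and the notation
is independent of the earlier sections. The proof has three parts.
\begin{itemize}[leftmargin=*,itemsep=2pt,topsep=4pt]
\item Sections~\ref{sec:pairs}--\ref{sec:square} construct random vertex
sets whose matching number cannot be learned from a few vertices.
\item Section~\ref{sec:switch} turns them into gadgets whose state cannot
be learned from half of their edges.
\item Section~\ref{sec:reduction} uses the gadgets to hide an induced
matching from a streaming algorithm.
\end{itemize}

\subsection{Hidden vertex sets}\label{sec:pairs}
\begin{definition}[Hidden pair]
A \emph{hidden pair} of size $K$ and order $t$ consists of a $K$-vertex
graph $\Gamma$ and two distributions $\mu_0,\mu_1$ on vertex sets $F$,
such that $F\cap S$ has the same law under both whenever $|S|<t$. We allow
real $t$, and call the vertices in $F$ \emph{present}.
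\begin{itemize}[leftmargin=*,itemsep=2pt,topsep=4pt]
\item The pair has \emph{gap} $\gamma$ if, for some $\theta$, always
$\nu(\Gamma[F])\le\theta K$ under $\mu_0$ and
$\nu(\Gamma[F])\ge(\theta+\gamma)K$ under $\mu_1$.
\item It is \emph{$\eta$-sharp} if, for some $s\ge K/11$, each side always
has exactly $s$ present vertices, and always
$|\nu(\Gamma[F])-bs|\le\eta s$ under $\mu_b$.
\end{itemize}
\end{definition}

\begin{proposition}[Small pairs of high order]\label{prop:pairs}
There is an absolute $\beta>0$ such that, for $0<\eta\le1/2$ and
$L\ge\eta^{-1/\beta}$, there is an $\eta$-sharp pair of size at most
$2^{L/2}$ and order $2^{L^\beta}$.
\end{proposition}

The first step is to obtain an arbitrary order with a fixed gap,
regardless of size.

\begin{lemma}[A starting pair]\label{lem:base}
For every integer $t\ge1$ there is a hidden pair of order $t$ and gap
$1/200$.
\end{lemma}
\begin{proof}
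Let $m$ be large. By the Gilbert--Varshamov bound applied to the dual
code, there is a subgroup $\calC$ of $\{\pm1\}^m$ of size at most
$2^{m/10}$ whose coordinates are $\Omega(m)$-wise independent and
unbiased. By Hoeffding's inequality and a union bound, some
$w_0\in\{\pm1\}^m$ has $|\langle w_0,g\rangle|\le m/2$ for all $g\in\calC$.
Let $\calC'=w_0\calC$ be its coset. Then $|\langle w,g\rangle|\le m/2$ for
all $w\in\calC'$ and $g\in\calC$.

\paragraph{Step 1: the graph.}
Put $R=\lceil4\sqrt m\rceil$ and $a(z)=[R-|z|]_+$. For $x\in\mathbb Z^m$
let $n_x=800t\prod_ia(x_i)^2$, and let $n_*=\sum_xn_x$. For each $x$ and
each $\varphi\in\{0,\frac14,\dots,\frac74\}$, each side has a \emph{class}
$(x,\varphi)$ of $n_x$ vertices. Thus $K=16n_*$. Join the left class
$(x,\varphi)$ completely to the right class $(x+w,\varphi)$ for every
$w\in\calC'$.

\paragraph{Step 2: the distributions.}
Draw $g$ uniformly from $\calC$ under $\mu_0$ and from $\calC'$ under
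$\mu_1$. The \emph{position} of a class is
$u=\langle x,g\rangle/m+\varphi$ on the left and
$u=\langle x,g\rangle/m+\varphi-1$ on the right. We want a fraction of about
$\psi(u)=[1-4\operatorname{dist}(u,2\mathbb Z)]_+$ of the class to be
present. Note that $\sum_\varphi\psi(z+\varphi)=1$ for every real $z$.

Let $\zeta=1/200$. Nonempty classes have $|u|\le R+2$. Jackson's theorem
approximates an $O(1)$-Lipschitz function on this interval to any fixed
error by a polynomial of degree $O(R)$. Approximating
$\zeta/8+(1-3\zeta/4)\psi$ to within $\zeta/8$ gives a polynomial $P$ with
$0\le P\le1-\zeta/2$ and $|P-\psi|\le3\zeta/4$ on the interval. Given $g$,
independently for each class, make present a uniformly random subset of
size
\[
   \lfloor n_xP(u)+U_1+\dots+U_t\rfloor,
\]
where the $U_i$ are independent and uniform on $[0,1]$. This size lies in
$[0,n_x]$ and is always within $\zeta n_x$ of $n_x\psi(u)$.

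\paragraph{Step 3: the order.}
We use a standard property of dithered rounding~\cite{gs}. If $Q$ is a
polynomial of degree $j<t$, then
$z\mapsto\E\,Q(\lfloor z+U_1+\dots+U_t\rfloor)$ is a polynomial of degree
at most $j$. Indeed, averaging over one $U_i$ and then differentiating is
the forward difference operator, and $j+1$ such differences annihilate
$Q(\lfloor z\rfloor)$.

The probability that $j$ given vertices of a class lie in a random subset
is a polynomial of degree $j$ in the size of the subset. Hence, for
$|S|<t$, the probability $\Pr[S\subseteq F\mid g]$ is a polynomial in $g$ of
degree $O(t\sqrt m)$. For large $m$ it has the same mean on $\calC$ and on
$\calC'$. These probabilities determine the law of $F\cap S$.

\paragraph{Step 4: the gap.}
Under $\mu_0$, the positions of adjacent classes differ by a number in
$[1/2,3/2]$, so $\psi$ vanishes at one of them. The present vertices in
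classes with $\psi(u)=0$ thus form a vertex cover, of size at most
$\zeta K$.

Under $\mu_1$, the left class $(x,\varphi)$ and the right class
$(x+g,\varphi)$ are adjacent and have the same position. Matching them
gives $\nu(\Gamma[F])\ge\sum_x\min\{n_x,n_{x+g}\}-\zeta K$. We have
$\sum_za(z)^2\ge2R^3/3$ and $\sum_za(z)a(z+1)=\sum_za(z)^2-R$. Therefore
\[
 \sum_x\sqrt{n_xn_{x+g}}\ \ge\ \Big(1-\frac3{2R^2}\Big)^mn_*\ \ge\ \frac{29}{32}\,n_* .
\]
By Cauchy--Schwarz,
$\sum_x\min\{n_x,n_{x+g}\}\ge(29/32)^2n_*/2\ge K/40$. The gap is at least
$1/40-2\zeta\ge1/200$.
\end{proof}

\subsection{Amplifying the gap}
A product construction makes any gap sharp, but leaves few vertices
present. A second product restores the density without affecting the
error.

\begin{lemma}[Sharpening]\label{lem:sharpen}
Let $0<\eta\le1/2$. A hidden pair of size $K$, order $t$, and gap $1/200$
yields an $\eta$-sharp pair of size at most $K^{C_\eta}$ and order
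$t/C_\eta$, where $C_\eta=\eta^{-O(1)}$.
\end{lemma}
\begin{proof}
Write $\gamma=1/200$. Pad each side to $K$ vertices with isolated, absent
vertices. Then give every vertex an isolated twin on the same side, which
is present exactly when the vertex is absent. The sides $A$ and $B$ now
have $2K$ vertices each, exactly $K$ of them present. The matching number
is unchanged.

\paragraph{The first product.}
Let $h=\lceil8\gamma^{-2}\ln(2/\eta)\rceil$. The graph $\Gamma_1$ has sides
$A^h$ and $B^h$. Join $x$ and $y$ if $x_iy_i$ is an edge for at least
$(\theta+\gamma/2)h$ indices $i$. A tuple is present if all its coordinates
are, so each side has $K^h$ present tuples.

Under $\mu_1$, extend a maximum matching to a bijection between the
present vertices of $A$ and $B$, and apply it coordinatewise. By
Hoeffding's inequality, all but an $e^{-\gamma^2h/2}\le\eta$ fraction of
the resulting pairs are edges. Under $\mu_0$, K\H onig's theorem gives a
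vertex cover of $\Gamma[F]$ of size at most $\theta K$. If present tuples
$x$ and $y$ are adjacent, they have at least $(\theta+\gamma/2)h$
coordinates in the cover between them. One of the two thus exceeds the
mean for its side by $\gamma h/4$. Such tuples form a vertex cover of size
at most $2e^{-\gamma^2h/8}K^h\le\eta K^h$.

\paragraph{The second product.}
Let $V_1$ be the vertex set of $\Gamma_1$ and put $k=2^h$. Exactly a $1/k$
fraction of $V_1$ is present. Each side of $\Gamma_2$ is a copy of $V_1^k$.
Join a left tuple $x$ to a right tuple $y$ if they differ in exactly one
coordinate $i$, with $x_i\in A^h$ adjacent to $y_i\in B^h$ in $\Gamma_1$. A
left tuple is present if exactly one coordinate is present and that
coordinate lies in $A^h$. Right tuples are treated likewise with $B^h$.
The present fraction of each side is
$\frac12(1-1/k)^{k-1}\ge1/(2e)$, as sharpness requires since $4e<11$.

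If two present tuples are adjacent, the coordinate in which they differ
is the present coordinate of both. The present part of $\Gamma_2$ is
therefore a disjoint union of copies of the present part of $\Gamma_1$,
one for each index $i$ and each choice of absent values in the other
coordinates. So the new pair is $\eta$-sharp. The presence of a new vertex
depends on at most $hk$ original vertices, and the size is
$2(2(2K)^h)^k\le K^{4hk}$. Take $C_\eta=4hk$.
\end{proof}

\subsection{Squaring the order}\label{sec:square}
A \emph{gadget} is a graph $Z$ with a set $T$ of \emph{terminals}, all on
one side. Its \emph{gain} is $\nu(Z)-\nu(Z-T)$. With error $\eta$, it
\emph{frees} its terminals if the gain is at most $\eta|T|$, and
\emph{occupies} them if the gain is at least $(1-\eta)|T|$.

\begin{lemma}[Attaching gadgets]\label{lem:attach}
Let $Z_1,Z_2,\dots$ be vertex-disjoint gadgets, each of which meets a
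graph $Y$ exactly in its terminals $T_i$, and frees or occupies them with
error $\eta$. Let $Y'$ be $Y$ without the occupied terminals. Then
\[
 \Big|\nu\Big(Y\cup\bigcup_iZ_i\Big)-\sum_i\nu(Z_i)-\nu(Y')\Big|
 \le\eta\sum_i|T_i| .
\]
\end{lemma}
\begin{proof}
By induction it suffices to treat one gadget. The two cases follow from
\begin{align*}
 \nu(Z-T)+\nu(Y)&\le\nu(Y\cup Z)\le\nu(Z)+\nu(Y),\\
 \nu(Z)+\nu(Y-T)&\le\nu(Y\cup Z)\le\nu(Z-T)+|T|+\nu(Y-T).\qedhere
\end{align*}
\end{proof}
We always attach the terminals of a gadget within one side of $Y$, so the
result is bipartite.

Given an $\eta$-sharp pair, let $\Gamma^+$ be $\Gamma$ with $s$ new
terminals joined to its whole left side. Write $\Gamma^+[F]$ for the
subgraph on $F$ and the terminals. Then $\nu(\Gamma^+[F])=s$, and the gain
is $s-\nu(\Gamma[F])$. With error $\eta$, this gadget frees its terminals
under $\mu_1$ and occupies them under $\mu_0$.

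\begin{lemma}[Squaring]\label{lem:square}
Let $\eta_0=10^{-3}$. An $\eta_0$-sharp pair of size $K$ and order $t$
yields a hidden pair of size at most $K^3$, order $t^2$, and gap $1/200$.
\end{lemma}
\begin{proof}
Take $s$ disjoint copies of $\Gamma$, whose vertices are always present.
For each vertex $v$ of $\Gamma$, attach a copy of $\Gamma^+$ whose
terminals are the $s$ copies of $v$. To sample the new distribution with
index $b$, draw $F\sim\mu_b$. Then draw the present set of the gadget of
each $v$ independently, from $\mu_1$ if $v\in F$ and from $\mu_0$
otherwise.

A set of fewer than $t^2$ vertices has $t$ or more vertices in fewer than
$t$ gadgets. The law of its present part depends on $F$ only through those
gadgets, so the order is $t^2$. By Lemma~\ref{lem:attach}, the matching
number is within $\eta_0Ks$ of $Ks+s\,\nu(\Gamma[F])$. The two cases are
therefore separated by at least $(1-2\eta_0)s^2-2\eta_0Ks\ge0.08Ks$. The
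size is $K^2+Ks\le\min\{12Ks,K^3\}$, so the gap is at least $1/200$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
Let $C=C_{\eta_0}$. Lemmas~\ref{lem:base} and~\ref{lem:sharpen} give an
$\eta_0$-sharp pair of order $2C$ and of some constant size $K_0$. Squaring
and then sharpening replaces $(K,t)$ by $(K^{3C},t^2/C)$. After $j$
repetitions the order is $C2^{2^j}$, and the logarithm of the size is at
most $(3C)^j\log K_0$.

For small $\beta$, the hypothesis makes $L$ larger than any given constant
and gives $C_\eta\le L^{1/4}$. Take the largest $j$ with
$(3C)^j\log K_0\le\sqrt L$. Then $2^j\ge L^{\beta'}$ for an absolute
$\beta'>0$. An $\eta_0$-sharp pair has gap $1/200$, so we may sharpen once
more, now to error $\eta$. The size is at most $2^{L^{3/4}}\le2^{L/2}$, and
the order is at least $2^{L^{\beta'}}L^{-1/4}\ge2^{L^\beta}$.
\end{proof}

\subsection{Hiding a bit from half of the edges}\label{sec:switch}
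\begin{definition}[Switch]
A \emph{switch} with error $\eta$ consists of two distributions on gadgets
with the same vertices, bipartition, and terminals. In state $1$ the
gadget always frees its terminals with error $\eta$, and in state $0$ it
always occupies them with error $\eta$. Its \emph{overhead} is the number
of vertices per terminal. A \emph{half-sample} keeps each edge
independently with probability $1/2$. The \emph{leakage} is the total
variation distance between the half-samples of the two states.
\end{definition}

We start from a version of the parity gadget of~\cite{ab}.

\begin{lemma}[Parity switch]\label{lem:parity}
For every integer $L\ge1$ there is a switch with one terminal, error zero,
overhead $8L+3$, and leakage at most $2^{-L}$.
\end{lemma}
\begin{proof}
Take vertices $(i,z)$ for $0\le i\le4L$ and $z\in\{0,1\}$, and attach a leaf
to $(4L,1)$. For bits $c_1,\dots,c_{4L}$, join $(i-1,z)$ to
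$(i,z\oplus c_i)$. The terminal $(0,0)$ is an end of a path with
$4L+\bigoplus_ic_i$ edges, so the gain is $\bigoplus_ic_i$. Choose the bits
uniformly subject to the required parity. If both edges of some layer are
missing from the half-sample, the remaining bits are uniform in both
states. The leakage is thus at most $(3/4)^{4L}\le2^{-L}$.
\end{proof}

\begin{lemma}[Improving a switch]\label{lem:improve}
Consider a switch with $N$ terminals, error $\eta'$, overhead $\kappa$, and
leakage at most $q$, and an $\eta$-sharp pair of size $K\le1/q$ and order
$t$. They yield a switch with at most $KN$ terminals, error $\eta+22\eta'$,
overhead at most $12\kappa$, and leakage at most $(Kq)^t$.
\end{lemma}
\begin{proof}
Take $N$ disjoint copies of $\Gamma^+$; their $sN$ terminals are the new
terminals. In state $b$, draw $F\sim\mu_b$. For each vertex $v$ of $\Gamma$,
attach an independent old switch to the $N$ copies of $v$, in state $1$ if
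$v\in F$ and in state $0$ otherwise.

Apply Lemma~\ref{lem:attach} with and without the new terminals. The gain
is within $2\eta'KN\le22\eta'sN$ of $N(s-\nu(\Gamma[F]))$, which gives the
error bound. There are $KN\kappa+sN\le12\kappa sN$ vertices.

The half-sample of an old switch in state $b'$ has a law of the form
$(1-q)\pi+q\pi_{b'}$, where $\pi$ does not depend on $b'$. Call the switch
\emph{revealing} when the second term is used. These events are
independent of each other and of $F$. If fewer than $t$ switches are
revealing, the whole half-sample has the same law for $b=0$ and $b=1$. The
probability that at least $t$ are revealing is at most $(Kq)^t$.
\end{proof}

\begin{proposition}[Tower-small leakage]\label{prop:switch}
For every sufficiently large integer $J$ and every $1\le X\le\tow(J)$,
there is a switch with at most $X^{2/3}$ terminals, error $2^{-J}$,
overhead $2^{O(J)}$, and leakage at most $1/X$.
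\end{proposition}
\begin{proof}
Let $\eta=46^{-J}$, $L_0=\lceil\eta^{-1/\beta}\rceil=2^{O(J)}$, and
$L_{j+1}=2^{L_j^\beta}$. For large $J$ we have $L_{j+1}\ge4L_j$ and
$L_{j+1}^{\beta/2}\ge2^{L_j^{\beta/2}}$, so $L_J\ge\tow(J)$.

Start with the parity switch of leakage $2^{-L_0}$. Given leakage
$2^{-L_j}$, apply Lemma~\ref{lem:improve} with the pair of
Proposition~\ref{prop:pairs} for $L=L_j$. The new leakage is at most
$2^{-L_jL_{j+1}/2}\le2^{-L_{j+1}}$. Stop at the first $j$ with
$L_j\ge\log X$; then $j\le J$. The error is at most $23^J\eta=2^{-J}$, and
the overhead is at most $12^J(8L_0+3)$. The logarithm of the number of
terminals is at most $\sum_{i<j}L_i/2\le\frac23\log X$.
\end{proof}

\subsection{From switches to streams}\label{sec:reduction}
We use the following theorem of Fischer et al.~\cite{flnrrs}; see
also~\cite{gkk}. For every large $K$ there is a bipartite graph on $K$
vertices whose edges are partitioned into $D=K^{\Omega(1/\log\log K)}$
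induced matchings $M_1,\dots,M_D$ of a common size $h=\Omega(K)$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For a small absolute constant $c_1>0$, put
\[
 J=\min\{\lfloor c_1\log(1/\epsilon)\rfloor,\ \log^*n\},\qquad
 X=\min\{n,\tow(J)\},\qquad K=\lfloor X^{1/4}\rfloor .
\]
By choosing $c$ small we may assume that $J$ is large. Take the switch of
Proposition~\ref{prop:switch}, with $N$ terminals and overhead
$\kappa=2^{O(J)}$. Since $X\ge\tow(J-1)$, we have $\kappa\le\log X$.

\paragraph{Step 1: the input.}
A \emph{block} starts from $N$ disjoint copies of the $K$-vertex graph
above and a uniformly random index $i\in[D]$. For each vertex $v$, attach
an independent switch to the $N$ copies of $v$. Its state is $1$ if $M_i$
covers $v$, and $0$ otherwise. A block has $KN\kappa\le n$ vertices. Take
$\lfloor n/(KN\kappa)\rfloor$ independent blocks and pad with isolated
vertices.

Let $E_0$ be the set of edges outside the switches. Let $E^*\subseteq E_0$
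consist of the copies of the chosen matching in each block, and let
$u=|E^*|=\Omega(n/\kappa)$. The input consists of all switch edges and a
set $E_1$ that contains each edge of $E_0$ independently with probability
$1/2$.

\paragraph{Step 2: a good output contains most of $E_1\cap E^*$.}
There are $O(u)$ terminals in all, so the error term in
Lemma~\ref{lem:attach} is $O(2^{-J}u)\le u/400$. For small $c_1$ we also
have $\epsilon n\le u/400$. Let $\nu_0$ be the sum of the matching numbers
of the switches. The chosen matchings are induced, so deleting the
occupied terminals leaves only the edges of $E^*$ in $E_0$. For any
$E'\subseteq E_0$, the switches together with $E'$ therefore have matching
number within $u/400$ of $\nu_0+|E'\cap E^*|$. Let $M$ be a
$(1-\epsilon)$-approximate matching. Taking $E'=E_1$ and then
$E'=M\cap E_0$ shows that $M$ misses at most $u/100$ edges of
$E_1\cap E^*$.

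\paragraph{Step 3: the memory holds little about $E^*$.}
Declare each input edge \emph{early} or \emph{late} by a fair coin. Present
the early edges in random order and then the late edges in random order;
the resulting order is uniform. Let $\Sigma$ be the memory after the early
edges, and suppose that it has $S$ bits. For $e\in E_0$, let $Y_e$ indicate
that $e$ lies in $E_1$ and is early. Let $\calW$ consist of the early switch
edges, the late edges of $E_1$, and the coins of the algorithm. Let $\calZ$
consist of the indices of the blocks and the late switch edges.

Given $\calW$, the pair $(Y,\Sigma)$ is independent of $\calZ$, and the
$Y_e$ are independent, with mean $1/3$ unless $e$ is late. Writing
$\mathrm H$ for entropy and $h_2$ for binary entropy,
\[
 \mathrm H(Y_{E^*}\mid\calW,\calZ)=\tfrac34h_2(1/3)\,u\ge0.68u .
\]
Order $E_0$. For each value $w$ of $\calW$, let
$I_e(w)=I(Y_e;\Sigma\mid Y_{<e},\calW=w)$. Then $0\le I_e\le1$ and
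$\sum_eI_e\le S$. By the chain rule and the independence of the $Y_e$,
every fixed $E'\subseteq E_0$ satisfies
$I(Y_{E'};\Sigma\mid\calW=w)\le\sum_{e\in E'}I_e(w)$.

Changing the index of one block changes the law of $\calW$ by at most
$K/X\le1/100$ in total variation, by the leakage bound. Up to this error,
that index is uniform and independent of $\calW$. Summing over the blocks,
\[
 I(Y_{E^*};\Sigma\mid\calW,\calZ)\le\E\sum_{e\in E^*}I_e(\calW)
 \le\frac SD+\frac u{100}.
\]

\paragraph{Step 4: conclusion.}
From $(\Sigma,\calW,\calZ)$ we can finish the run on the late edges. With
probability at least $2/3$ the output is a good matching, and by Step~2 it
then determines $Y_{E^*}$ up to $u/100$ coordinates. Hence
\[
 \mathrm H(Y_{E^*}\mid\Sigma,\calW,\calZ)\le1+h_2(0.01)\,u+u/3\le1+0.42u .
\]
Together with Step~3, this gives $S/D\ge u/4-1$. Thus
$S=\Omega(nD/\kappa)\ge nX^{\Omega(1/\log\log X)}$. If $X=n$, this is the
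second bound of the theorem. Otherwise $X=\tow(J)<n$, so
$J=\lfloor c_1\log(1/\epsilon)\rfloor$ and $S\ge n\tow(J-1)$, which gives
the first.
\end{proof}

\section*{AI use and verification}
This paper was written by an AI model. Its proofs have not been formally
verified.

\end{document}
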